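\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stable Blow-Up for mKP-I]{Local Well-Posedness and Stable Blow-Up for the Integrable Modified KP-I Equation}
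\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrable modified Kadomtsev--Petviashvili I equation is locally well-posed for smooth decaying data of any size, with no spectral assumptions. It is not globally well-posed: an open set of data blows up in finite time, at a single point, at the rate $(T-t)^{-1}$ and with an explicit universal profile.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for the integrable modified Kadomtsev--Petviashvili I equation (mKP-I)
\begin{equation}\label{mkp}
u_t+u_{xxx}+6u^2u_x+6u_xw-3w_y=0,\qquad w_x=u_y,\qquad u|_{t=0}=u_0,
\end{equation}
where $u(x,y,t)$ is real. Its two closest relatives, KP-I and mKP-II, are globally well-posed for large data \cite{MST,IKT,KM}. We construct a local flow for \eqref{mkp} and show that this flow develops singularities in a stable way.

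The class of data comes from the Miura transformation
\begin{equation}\label{miura}
V=v-iu_x,\qquad v=w+u^2,
\end{equation}
which takes solutions of \eqref{mkp} to \emph{complex} solutions of the KP-I equation
\begin{equation}\label{kp}
V_t+V_{xxx}+6VV_x=3q_y,\qquad q_x=V_y.
\end{equation}
Let $\Gamma^\alpha$ denote any product of $|\alpha|$ of the vector fields $\dx,\dy,y\dx$. Define Fr\'echet spaces of functions on $\R^2$ by
\[
X=\{f:\Gamma^\alpha f\in L^2\text{ for all }\alpha\},\qquad
Y=\{f:|D_x|^{-1/2}\Gamma^\alpha f\in L^2\text{ for all }\alpha\}.
\]
Let $Z$ be the set of real $u\in X$ for which there are real $v\in Y$ and $p\in X$ with
\[
v_x=u_y+2uu_x,\qquad p_x=v_y.
\]
These conditions express the usual zero-mass constraint of KP for the function $V$. The functions $v,p$ are unique, and $Z$ has the topology of $(u,v,p)\in X\times Y\times X$. An element of $Z$ can be prescribed arbitrarily on any bounded set (Remark \ref{rich}). A \emph{solution} on an interval $I$ is a function $u\in C(I;Z)\cap C^1(I;X)$ satisfying \eqref{mkp} with $w=v-u^2$.

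\begin{theorem}\label{thm-local}
For each $u_0\in Z$, problem \eqref{mkp} has a unique maximal solution, defined on an open interval $I(u_0)\ni0$. If $I\subset I(u_0)$ is a compact interval containing $0$, then the solutions with data near $u_0$ exist on $I$, and the data-to-solution map is continuous into $C(I;Z)$.
\end{theorem}

The blow-up profile is the stationary solution
\begin{equation}\label{Q}
Q(x,y)=\frac{4(x^2+2xy-1)}{(1+x^2)^2+4(x+y)^2}.
\end{equation}

\begin{theorem}\label{thm-blowup}
There is a nonempty open set $\mathcal O\subset Z$ such that $T=\sup I(u_0)$ is finite for every $u_0\in\mathcal O$. Moreover, for each such $u_0$ there is $\delta>0$ with the following properties.
\begin{enumerate}
\item[(i)] The solution extends to a classical solution on $\R^2\times[0,T+\delta)$ with one point $(x_*,y_*,T)$ removed. The extension is again a solution in $Z$ on $(T,T+\delta)$.
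\item[(ii)] There are real $C^1$ functions $x(t),y(t),\lambda(t)$, with $(x(T),y(T))=(x_*,y_*)$ and $\lambda(T)=0\ne\lambda'(T)$, such that
\[
\sup_{0<|t-T|<\delta}\ \left\|u(x,y,t)-\frac1{\lambda(t)}Q\left(\frac{x-x(t)}{\lambda(t)},\frac{y-y(t)}{\lambda(t)^2}\right)\right\|_{L^\infty(\R^2)}<\infty .
\]
In particular, $(T-t)\|u(t)\|_{L^\infty}\to4/|\lambda'(T)|$ as $t\uparrow T$.
\end{enumerate}
\end{theorem}

The scaling $\sigma u(\sigma x,\sigma^2y,\sigma^3t)$ preserves \eqref{mkp} and multiplies $\|u\|_{L^2}^2$ by $\sigma^{-1}$. So blow-up occurs with arbitrarily small $L^2$ norm, and it is faster than the self-similar rate $(T-t)^{-1/3}$. The substitution $u(x+ay+3a^2t,y+6at,t)$ adds $6auu_x$ to the right side of \eqref{mkp}, so the results carry over to the integrable Gardner equation in $2+1$ dimensions. We do not treat data of finite regularity, and we do not decide whether small data in $Z$ give global solutions.

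The modified KP equation goes back to \cite{Ko,JM,KD84}. It differs by the term $u_xw$ from the non-integrable equation of the same name considered in \cite{CKS}. Kenig and Martel \cite{KM} proved global well-posedness of mKP-II in the energy space, using a Miura transformation which in that case is real. For \eqref{mkp} this route meets two obstacles. Energy estimates for complex solutions of \eqref{kp} lose a derivative, and the conserved quantity $\re\int V^2=\int(v^2-u_x^2)$ has no sign. Konopelchenko and Dubrovsky \cite{KD92} developed a formal inverse scattering theory and found lump solutions.

The closest earlier work is that of Qiu and Wang \cite{QW}. They write the polynomial $\tau$-functions of lumps as Gram determinants with entries $\int\phi_i\,\overline{\phi_j'}$ and point out that these can have real zeros. They give conditions on the spectral parameters, sharp for higher-order lumps, which exclude zeros. Thus singular members of these finite-dimensional rational families were known. We know of no earlier well-posedness theorem for \eqref{mkp}, and of no earlier result on the stability or the profile of its singularities. Explicit singular solutions of other integrable equations in the plane were found by Ozawa \cite{Oz} and Taimanov \cite{Ta}.

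\subsection{The Scattering Method: Local Theory}

Equation \eqref{kp} is the compatibility condition of the Lax pair
\begin{equation}\label{lax}
\psi_y=i(\dx^2+V)\psi,\qquad \psi_t=B\psi,\qquad B=B_0-6V\dx-3V_x+3iq,
\end{equation}
where $B_0=-4\dx^3$. The first equation is a Schr\"odinger equation with time $y$, and its scattering operator evolves linearly in $t$ \cite{Ma,Zh90}. For large $V$ this operator does not determine $V$; for instance, it does not detect lumps.

We therefore use the scattering operator only at high frequency. Retaining the scattering data only outside a bounded set, so that eigenvalues and spectral singularities need never be located, is a device due to Zhou \cite{Zh89}. Jenkins, Liu, Perry and Sulem \cite{JLPS} used it, with cut-off potentials of small norm, for the derivative NLS equation. Here we cut $V$ into finitely many small pieces and prove that the linearized scattering map is bounded below at high $x$-frequency. This removes the loss of a derivative. At bounded $x$-frequency there is no loss, and we use the equation itself.

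\subsection{The Scattering Method: Singularities}

From a solution $u$ of \eqref{mkp} and a solution $\psi$ of \eqref{lax}, a binary Darboux transformation produces a new solution $u-2\im(\tau_x/\tau)$, where
\[
\tau=\tfrac12|\psi|^2+iH,\qquad H\text{ real}.
\]
This is the rank-one Gram structure of \cite{QW}, now on an arbitrary background. The equation $\tau=0$ amounts to three real equations for $(x,y,t)$, as in the example of \cite{Ta}. Nondegenerate zeros are therefore isolated and persist under perturbation.

We produce such a zero on the background $u=0$. The construction uses the fact that a free wave whose frequencies have one sign can have a current of the opposite sign on a half-line, known as quantum backflow \cite{BM}. The transformation is invertible, so it carries a neighborhood of $0$ to a full neighborhood of the singular solution. For a similar use of B\"acklund transformations in soliton stability, see \cite{MP}.

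Section \ref{sec-direct} treats the scattering map, and Section \ref{sec-kp} solves the complex KP-I equation. Section \ref{sec-recon} recovers $u$ from $V$ and proves Theorem \ref{thm-local}. Section \ref{sec-sing} proves Theorem \ref{thm-blowup}. Elementary facts about the function spaces are collected in Appendix \ref{app}.

\section{The Direct Scattering Map}\label{sec-direct}

Let $\W$ be the Wiener algebra of functions on $\R$ with integrable Fourier transform, normed so that $\|f\|_{L^\infty}\le\|f\|_\W$ and $\|fg\|_\W\le\|f\|_\W\|g\|_\W$. Set
\[
\|f\|_0=\|(2|D_x|)^{-1/2}f\|_{L^2(\R^2)},\qquad
\|f\|_N=\sum_{|\alpha|\le N}\|\Gamma^\alpha f\|_0,\qquad
\|f\|_*=\int\|f(\cdot,y)\|_\W\,dy .
\]
The space $Y_N$ is normed by $\|\cdot\|_N$, and $Y_*$ by $\|\cdot\|_0+\|\cdot\|_*$. By Lemma \ref{lem-basic}, $\|f\|_*\lesssim\|f\|_2$. Let $Y_c$ consist of the functions whose Fourier transform belongs to $C_c^\infty(\{(\xi,\eta):\xi\neq0\})$. We write
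\[
L=-\dx^3+3\dx^{-1}\dy^2,\qquad \cN(V)=-3\dx(V^2).
\]
The symbols $C(\cdot)$ and $C_N(\cdot)$ denote increasing functions.

\subsection{The scattering operator}

For a function or operator $W$ depending on $y$, let $\widetilde W(y)=e^{-iy\dx^2}W(y)e^{iy\dx^2}$. For $V\in Y_*$, let $U(y,y')$ be the solution of
\[
\dy U=i\widetilde VU,\qquad U(y',y')=1,
\]
acting on $L^2(\R)$. It is defined for $y,y'\in[-\infty,\infty]$ and has norm at most $e^{\|V\|_*}$. The scattering operator is $S(V)=U(\infty,-\infty)$. Part (i) of the next lemma is a dual form of a bilinear identity of Ozawa and Tsutsumi \cite{OT}.

\begin{lemma}\label{lem-Phi}
\begin{enumerate}
\item[(i)] The map $\cT W=i\int\widetilde W\,dy$ extends to a unitary map from $Y_0$ onto the Hilbert--Schmidt operators, and $\cT(e^{tL}W)=e^{tB_0}(\cT W)e^{-tB_0}$.
\item[(ii)] The map $\Phi(V)=\cT^{-1}(S(V)-1)$ is smooth from $Y_*$ to $Y_0$, and for $j\geq1$
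\begin{equation}\label{multi}
\|d^j\Phi(V)(W_1,\dots,W_j)\|_0\le C_j(\|V\|_*)\,\|W_1\|_0\prod_{i\geq2}\|W_i\|_* .
\end{equation}
\item[(iii)] If $V,W_i\in Y$, $j\geq0$ and $\Gamma\in\{\dx,\dy,y\dx\}$, then
\begin{multline}\label{leib}
\Gamma\,d^j\Phi(V)(W_1,\dots,W_j)=d^{j+1}\Phi(V)(\Gamma V,W_1,\dots,W_j)\\
+\sum_i d^j\Phi(V)(W_1,\dots,\Gamma W_i,\dots,W_j).
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In Fourier space, $\cT W$ has kernel $\frac i{2\pi}\widehat W(k-l,l^2-k^2)$. The map $(k,l)\mapsto(\xi,\eta)=(k-l,l^2-k^2)$ is a bijection from $\{k\ne l\}$ onto $\{\xi\ne0\}$, with Jacobian $2|\xi|$. Also $\xi^3+3\eta^2/\xi=4(k^3-l^3)$.

(ii) The $n$th term of the Dyson series is
\[
\int_{y_1>\dots>y_n}i\widetilde V_1(y_1)\cdots i\widetilde V_n(y_n)\,dy_1\cdots dy_n
\]
with all $V_m=V$. Allow the $V_m$ to differ, and integrate first in one chosen variable $y_m$. This produces $\cT(1_IV_m)$ for an interval $I$ in $y$, an operator of Hilbert--Schmidt norm at most $\|V_m\|_0$. Bound the other factors in operator norm. The $n$th term of $d^j\Phi(V)$ is a sum of $n!/(n-j)!$ such integrals. Each is at most
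\[
\|W_1\|_0\prod_{i\ge2}\|W_i\|_*\cdot\frac{\|V\|_*^{n-j}}{(n-j)!},
\]
and the series converges.

(iii) Replace $W$ by $W(x+a,y)$, $W(x,y+a)$ or $W(x+ay,y)$. This conjugates $\widetilde W$ by $e^{a\dx}$, $e^{ia\dx^2}$ or $e^{-iax/2}$ respectively, and in the second case it also shifts $y$. Both $\cT$ and $S$ are conjugated in the same way, so $\Phi$ commutes with the three substitutions. Now differentiate in $a$.
\end{proof}

In particular $dW\mapsto d\Phi(V)\,dW$ extends to a bounded operator on $Y_0$, which depends continuously in norm on $V$ with respect to $\|\cdot\|_*$. Also, $\Phi$ maps $Y$ continuously to $Y$.

\begin{lemma}\label{lem-tame}
Let $V\in Y$, $N\ge10$ and $|\alpha|=N$. Then $\|\Phi(V)\|_N\le C_N(\|V\|_N)$, and
\begin{align}
\|\Gamma^\alpha\Phi(V)-d\Phi(V)\Gamma^\alpha V\|_0&\le C_N(\|V\|_{N-1}),\label{tame1}\\
\|\jb{D_x}^{-1}d^2\Phi(V)(V_x,V_x)\|_N&\le C_N(\|V\|_N).\label{tame2}
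\end{align}
\end{lemma}

\begin{proof}
By \eqref{leib}, we must estimate terms $d^j\Phi(V)(\Gamma^{\beta_1}V,\dots,\Gamma^{\beta_j}V)$ with all $|\beta_i|\geq1$. In \eqref{multi}, take $W_1$ to be a factor of highest order.

In \eqref{tame1} that factor has order at most $N-1$, and the others have order at most $N/2\le N-3$. This proves \eqref{tame1}, and the bound on $\|\Phi(V)\|_N$ follows in the same way.

In \eqref{tame2} the other factors have order at most $N/2+1\le N-2$. The highest order exceeds $N$ only in the terms $d^2\Phi(V)(\dx\Gamma^\alpha V,V_x)$ with $|\alpha|=N$. Such a term equals
\[
\dx\,d^2\Phi(V)(\Gamma^\alpha V,V_x)-d^3\Phi(V)(V_x,\Gamma^\alpha V,V_x)-d^2\Phi(V)(\Gamma^\alpha V,V_{xx}),
\]
and $\jb{D_x}^{-1}$ absorbs the derivative $\dx$.
\end{proof}

\subsection{Time evolution of the scattering operator}

Let $V\in Y$ and $q\in X$ satisfy $q_x=V_y$, and put $K=-V_{xxx}-6VV_x+3q_y$. A direct computation gives $iK=B_y-[i(\dx^2+V),B]$. Integrating the $y$-derivative of $U(y_1,y)\widetilde B(y)U(y,y_0)$, we find, on smooth vectors,
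\begin{equation}\label{flux}
\int_{y_0}^{y_1}U(y_1,y)\,i\widetilde K(y)\,U(y,y_0)\,dy=\widetilde B(y_1)U(y_1,y_0)-U(y_1,y_0)\widetilde B(y_0).
\end{equation}

\begin{lemma}\label{lem-evol}
Suppose that $V,G\in C([0,T];Y)$ and
\[
V(t)=e^{tL}V(0)+\int_0^te^{(t-s)L}\big(\cN(V)+G\big)\,ds .
\]
Then
\[
\Phi(V(t))=e^{tL}\Phi(V(0))+\int_0^te^{(t-s)L}\,d\Phi(V)G\,ds .
\]
\end{lemma}

\begin{proof}
For $W\in Y_c$, apply \eqref{flux} to $W$ and let $y_0\to-\infty$, $y_1\to\infty$. By Lemma \ref{lem-Phi}(i), the result is $d\Phi(W)(LW+\cN(W))=L\Phi(W)$. Since $e^{tL}$ preserves $Y_c$, the map $\Phi_t(W)=e^{-tL}\Phi(e^{tL}W)$ satisfies
\[
\Phi_t(W)-\Phi(W)=-\int_0^te^{-sL}\,d\Phi(e^{sL}W)\,\cN(e^{sL}W)\,ds .
\]
By density this holds for every $W\in Y$. Now $W(t)=e^{-tL}V(t)$ is $C^1$ in $Y$, with derivative $e^{-tL}(\cN(V)+G)$. The chain rule gives $\frac d{dt}\Phi_t(W(t))=e^{-tL}d\Phi(V)G$.
\end{proof}

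\subsection{A lower bound at high frequency}

Let $P_R$ be the Fourier projection onto $|\xi|\le R$. It commutes with $\Gamma^\alpha$, with $e^{tL}$, and with multiplication by functions of $y$.

\begin{proposition}\label{prop-coer}
For every $V_0\in Y$ there are $R,C,\delta>0$ with the following property. If $V,V'\in Y$ lie within $\delta$ of $V_0$ in the norm $\|\cdot\|_*$, and $W\in Y_0$, then
\begin{align}
\|W\|_0&\le C\big(\|d\Phi(V)W\|_0+\|P_RW\|_0\big),\label{coer1}\\
\|V-V'\|_0&\le C\big(\|\Phi(V)-\Phi(V')\|_0+\|P_R(V-V')\|_0\big).\label{coer2}
\end{align}
\end{proposition}

\begin{proof}
By the norm continuity of $d\Phi$, it suffices to prove \eqref{coer1} for $V=V_0$. Since $d\Phi(V_0)$ is bounded, we may assume $P_RW=0$. By density we may also assume $W\in Y_c$ and $\|W\|_0=1$.

Put $U(y)=U(y,-\infty)$ and $\Lambda=e^{\|V_0\|_*}$. Then
\[
\cT d\Phi(V_0)W=S(V_0)\,\cM W,\qquad \cM W=\int U(y)^{-1}\,i\widetilde W(y)\,U(y)\,dy .
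\]
Since $\|S(V_0)^{-1}\|\le\Lambda$, we need a lower bound for the Hilbert--Schmidt norm $\|\cM W\|_{HS}$.

\emph{Step 1: cutting the potential.} Fix an integer $n\geq2$. Partition the $y$-axis into finitely many consecutive intervals of positive length, on each of which $\int\|V_0\|_\W\,dy\le n^{-2}$. For some residue class modulo $n$, the union $E$ of the intervals with index in that class satisfies $\|1_EW\|_0^2\le1/n$.

The complement of $E$ is a union of intervals $I_j$ at positive distance from each other, with $\eps_j=\int_{I_j}\|V_0\|_\W\,dy\le1/n$. As $W$ varies, only $n$ families $\{I_j\}$ occur.

Let $T_j=\cT(1_{I_j}W)$, and let $U_j$ be the value of $U$ at the right endpoint of $I_j$. On $I_j$, the function $i\widetilde W$ has the primitive $\cT(1_{I_j\cap(-\infty,y)}W)$, whose Hilbert--Schmidt norm is at most $\|1_{I_j}W\|_0$. Integration by parts and the Cauchy--Schwarz inequality give
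\begin{equation}\label{cut}
\Big\|\cM W-\sum_jU_j^{-1}T_jU_j\Big\|_{HS}\le C\|1_EW\|_0+C\sum_j\eps_j\|1_{I_j}W\|_0\le Cn^{-1/2},
\end{equation}
with constants depending only on $\|V_0\|_*$. Moreover,
\begin{equation}\label{diag}
\sum_j\|U_j^{-1}T_jU_j\|_{HS}^2\ge\Lambda^{-4}\sum_j\|1_{I_j}W\|_0^2\geq\tfrac12\Lambda^{-4}.
\end{equation}

\emph{Step 2: almost orthogonality.} We claim that, for fixed $n$ and $i\ne j$, the inner product of $U_i^{-1}T_iU_i$ and $U_j^{-1}T_jU_j$ tends to zero as $R\to\infty$, uniformly in $W$.

Each $U_j$ is the scattering operator of a cut-off of $V_0$, so $U_j-1$ is compact by Lemma \ref{lem-Phi}(ii). The inner product therefore has the form
\[
\big\langle(1+A)T_i(1+A'),T_j\big\rangle_{HS},
\]
with $A,A'$ compact and independent of $R$. Since $\cT$ is unitary, $\jb{T_i,T_j}_{HS}=0$.

Approximate $A,A'$ in norm by finite sums of rank-one operators built from functions with Fourier transforms in $C_c^\infty(-\ell,\ell)$. For these approximants $AT_iA'=0$ once $R>2\ell$. The remaining terms have the form $\jb{T_if_1,T_jf_2}$ or $\jb{T_i^*f_1,T_j^*f_2}$, with $\hat f_1,\hat f_2\in C_c^\infty(-\ell,\ell)$. The second form reduces to the first, because $(\cT W)^*=-\cT\overline W$.

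Let $\widehat W(\xi,y)$ now denote the Fourier transform in $x$ only. Then
\[
\widehat{T_if_1}(k)=\frac i{2\pi}\int_{I_i}\int e^{iy(2k\xi-\xi^2)}\,\widehat W(\xi,y)\hat f_1(k-\xi)\,d\xi\,dy .
\]
The phase is linear in $k$. Integrating in $k$ first, we obtain
\[
|\jb{T_if_1,T_jf_2}|\lesssim\int_{I_i\times I_j}\int_{|\xi-\xi'|<2\ell}\frac{|\widehat W(\xi,y)|\,|\widehat W(\xi',y')|}{\jb{y\xi-y'\xi'}^2}\,d\xi\,d\xi'\,dy\,dy' .
\]
On $I_i\times I_j$ we have $1+|y|+|y'|\lesssim|y-y'|$. Since $|\xi|,|\xi'|>R$, for large $R$ we have $|\xi'|\sim|\xi|$ and
\[
|y\xi-y'\xi'|\ge|\xi||y-y'|-2\ell|y'|\geq\tfrac12|\xi||y-y'| .
\]
Schur's test for the kernel $|\xi\xi'|^{1/2}\jb{y\xi-y'\xi'}^{-2}$ now gives $|\jb{T_if_1,T_jf_2}|\lesssim R^{-1}\|W\|_0^2$. This proves the claim.

By \eqref{cut}, \eqref{diag} and the claim, $\|\cM W\|_{HS}\ge\frac12\Lambda^{-2}-Cn^{-1/2}$ for $R$ large depending on $n$. Choose $n$ large, and then $R$.
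\end{proof}

\section{Unique Solvability of the Complex KP-I Equation}\label{sec-kp}

By a \emph{KP solution} we mean a complex function $V\in C(I;Y)$ with
\begin{equation}\label{duh}
V(t)=e^{tL}V(0)+\int_0^te^{(t-s)L}\cN(V)\,ds .
\end{equation}
Suppose that a continuous function $V$ satisfies $(V_t+V_{xxx}+6VV_x)_x=3V_{yy}$ in distributions and is bounded in $Y$ locally in $t$. Then it is a KP solution. Indeed, testing against $Y_c$ gives \eqref{duh}, and \eqref{duh} gives continuity in $Y$.

\begin{theorem}\label{thm-kp}
Each $V_0\in Y$ is the initial value of a unique maximal KP solution, defined on an open interval. On any compact subinterval containing $0$, the solutions with nearby data exist and depend continuously on the data, with values in $C(I;Y)$.
\end{theorem}

\begin{proof}
It suffices to prove uniqueness, and to prove existence and continuous dependence on a short interval for data near $V_0$. One then covers a compact trajectory by finitely many such neighborhoods. By the symmetry $(x,t)\mapsto(-x,-t)$ we consider only $0\le t\le1$. Fix $R$ and $\delta$ from Proposition \ref{prop-coer}. Constants may depend on $V_0$.

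\emph{Step 1: regularization.} For $0<\eps<1$, replace $L$ in \eqref{duh} by $L_\eps=L+\eps\dx^2$. We have $\|\jb{D_x}e^{\eps t\dx^2}\|\lesssim(\eps t)^{-1/2}$. By Lemma \ref{lem-basic}(ii), the contraction principle gives a local solution $V$ in $Y_{10}$, which continues as long as $\|V\|_{10}$ is bounded. If $V(0)\in Y$, the same estimate and the singular Gronwall inequality show, by induction on $N$, that $V$ is continuous in $Y$ on this whole interval.

\emph{Step 2: bounds independent of $\eps$.} Put $z=\Phi(V)$. By \eqref{leib},
\[
d\Phi(V)V_{xx}=z_{xx}-d^2\Phi(V)(V_x,V_x).
\]
Lemma \ref{lem-evol} with $G=\eps V_{xx}$ therefore gives
\[
z(t)=e^{tL_\eps}z(0)-\eps\int_0^te^{(t-s)L_\eps}\,d^2\Phi(V)(V_x,V_x)\,ds .
\]
For $N\geq10$, Lemmas \ref{lem-tame} and \ref{lem-basic} yield
\begin{align*}
\|z(t)\|_N&\le C_N(\|V(0)\|_N)+\sqrt\eps\,C_N\big(\sup_{s\le t}\|V(s)\|_N\big),\\
\|P_RV(t)\|_N&\le C_N\|V(0)\|_N+C_N\int_0^t\|V\|_{N-1}\|V\|_N\,ds .
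\end{align*}
Apply \eqref{coer1} to $W=\Gamma^\alpha V$ with $|\alpha|=N$, and use \eqref{tame1}. As long as $\|V-V_0\|_*<\delta$, we get
\begin{multline}\label{apriori}
\|V(t)\|_N\le C_N(\|V(0)\|_N)+C_N(\|V(t)\|_{N-1})\\
+C_N\int_0^t\|V\|_{N-1}\|V\|_N\,ds+\sqrt\eps\,C_N\big(\sup_{s\le t}\|V(s)\|_N\big).
\end{multline}

Choose $\delta_1<1$ so that $\|V-V_0\|_9\le\delta_1$ implies $\|V-V_0\|_*<\delta$. Let
\[
A=\|V_0\|_{10}+1+2C_{10}(\|V_0\|_{10}+1),
\]
and take $\|V(0)-V_0\|_{10}\le\eta<\delta_1$. Suppose that $\|V\|_{10}\le2A$ and $\|V-V_0\|_9\le\delta_1$ on $[0,t]$. Then \eqref{apriori} and Duhamel's formula give
\begin{align*}
\|V(t)\|_{10}&\le A+C(A)(t+\sqrt\eps),\\
\|V(t)-V_0\|_9&\le C\eta+\|e^{tL_\eps}V_0-V_0\|_9+C(A)t .
\end{align*}
Both assumptions are strictly improved if $\eta$, $\eps$ and $t$ are small. So they hold on an interval $[0,T]$ that depends only on $V_0$.

Now use \eqref{apriori} inductively for $N>10$, with Gronwall's inequality and a continuity argument for the last term. We obtain
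\begin{equation}\label{high}
\sup_{[0,T]}\|V\|_N\le C_N(\|V(0)\|_N)
\end{equation}
for all $\eps$ below a threshold that depends on $N$ and $\|V(0)\|_N$.

\emph{Step 3: differences.} Let $V,V'$ be solutions with parameters $\eps,\eps'\geq0$. Assume that they are bounded in $Y_{10}$ and stay within $\delta$ of $V_0$ in $\|\cdot\|_*$. Put $d=\|V(0)-V'(0)\|_0+\eps+\eps'$. Lemma \ref{lem-evol} and \eqref{multi} give $\|\Phi(V)-\Phi(V')\|_0\lesssim d$. Lemma \ref{lem-basic}(ii) gives
\[
\|P_R(V-V')(t)\|_0\lesssim d+\int_0^t\|V-V'\|_0\,ds .
\]
By \eqref{coer2} and Gronwall's inequality, $\|V-V'\|_0\lesssim d$.

This proves uniqueness for short times, hence for all times. Interpolating with \eqref{high}, we see that the regularized solutions converge in $C([0,T];Y)$ as $\eps\to0$. The limit is a KP solution, and the same interpolation shows that it depends continuously on its initial value.
\end{proof}

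\section{Reconstruction of the mKP-I Solution}\label{sec-recon}

We use two classical local identities, the elementary and binary Darboux transformations; see \cite{MS}. Let $(V,q)$ be a classical solution of \eqref{kp}, and let $g,\psi$ solve \eqref{lax}.

\begin{itemize}
\item[(D1)] Where $g\neq0$, the pair $(V+2(\log g)_{xx},\,q+2(\log g)_{xy})$ solves \eqref{kp}, and $\psi_x-(g_x/g)\psi$ solves its Lax pair.
\item[(D2)] Suppose that $\overline\chi$ solves the Lax pair of $(\overline V,\overline q)$. Then the form
\begin{multline*}
\qquad\omega(\psi,\chi)=\psi\chi\,dx+i(\psi_x\chi-\psi\chi_x)\,dy\\
-\big[4(\psi_{xx}\chi-\psi_x\chi_x+\psi\chi_{xx})+6V\psi\chi\big]\,dt
\end{multline*}
is closed. Let $d\tau=\omega(\psi,\chi)$ and $d\sigma=\omega(g,\chi)$. Where $\tau\ne0$, the pair $(V+2(\log\tau)_{xx},\,q+2(\log\tau)_{xy})$ solves \eqref{kp}, and both $\psi/\tau$ and $g-\sigma\psi/\tau$ solve its Lax pair.
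\end{itemize}

The classes $\cA$, $\cP$, $\cH$ used below are defined in Appendix \ref{app}.

\subsection{Solutions of the Lax pair}

Let $V$ be a KP solution, and suppose that $q_0\in X$ satisfies $\dx q_0=\dy V(0)$. Then
\begin{equation}\label{qdef}
q(t)=e^{tL}q_0-3\int_0^te^{(t-s)L}(V^2)_y\,ds
\end{equation}
belongs to $C(I;X)$ and satisfies $q_x=V_y$. So \eqref{kp} holds and $V\in C^1(I;X)$.

The left side of \eqref{flux} is now $\partial_tU(y_1,y_0)$. The coefficients of $B(y)-B_0$ lie in $X$. Hence they tend to zero in every $H^k(\R)$ as $|y|\to\infty$, locally uniformly in $t$. It follows that
\begin{equation}\label{Ut}
\partial_tU(y,-\infty)=\widetilde B(y)U(y,-\infty)-U(y,-\infty)B_0 .
\end{equation}
The operators $U$ also act on the algebra $\C\oplus\W$, where $e^{iy\dx^2}$ is an isometry. Identity \eqref{Ut} holds on smooth vectors of that space as well.

\begin{lemma}\label{lem-psi}
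For $V\in Y$ and $f\in\cS(\R)$, put $\psi[V,f]=e^{iy\dx^2}U(y,-\infty)f$.
\begin{enumerate}
\item[(i)] The map $(V,f)\mapsto\psi[V,f]$ is continuous into $\cH$.
\item[(ii)] Every solution $\psi\in\cH$ of the first equation in \eqref{lax} equals $\psi[V,f]$ for a unique $f\in\cS$, which depends continuously on $(V,\psi)$.
\item[(iii)] For $(V,q)$ as above, $\psi[V(t),e^{tB_0}f]$ solves both equations in \eqref{lax}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=x+2iy\dx=e^{iy\dx^2}xe^{-iy\dx^2}$. We have $[J,V]=2iyV_x$ and $[\dx,V]=V_x$, and $\|\Gamma^\alpha V\|_*<\infty$ for all $\alpha$. By induction and Duhamel's formula, $U(y,y')$ is continuous on $\cS$ and depends continuously on $V$, uniformly in $y,y'$. The equation converts $y$-derivatives into $x$-derivatives. This proves (i), and also (ii), with $f=U(-\infty,0)\psi(\cdot,0)$. Part (iii) is \eqref{Ut}.
\end{proof}

\begin{lemma}\label{lem-unimod}
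Suppose that $g$ solves \eqref{lax} on an open set, with $q_x=V_y$ and $|g|=1$. Then $u=-ig_x/g$ and $w=-ig_y/g$ are real and satisfy the equations in \eqref{mkp} and \eqref{miura}.
\end{lemma}

\begin{proof}
Write locally $g=e^{i\phi}$. The first equation in \eqref{lax} is \eqref{miura}. The imaginary part of the second, divided by $g$, is
\[
\phi_t=-u_{xx}+4u^3-6uv+3\re q .
\]
Differentiate in $x$, and use $v_x=u_y+2uu_x$ and $\re q_x=v_y$. The result is
\begin{equation}\label{uform}
u_t=-u_{xxx}-6vu_x+3(v-u^2)_y ,
\end{equation}
which is \eqref{mkp}.
\end{proof}

\subsection{Propagation of the Miura structure}

For $u_0\in Z$, put $V_0=v_0-i\dx u_0\in Y$ and $q_0=p_0-i\dy u_0\in X$.

\begin{proposition}\label{prop-recon}
Let $V$ be the KP solution on an interval $I$ with $V(0)=V_0$, and let $q$ be given by \eqref{qdef}. Then \eqref{mkp} has a solution $u$ on $I$ with $V=v-iu_x$ and $q=p-iu_y$. Moreover, \eqref{lax} has a solution $g$ with $|g|=1$ and $g_x=iug$.
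\end{proposition}

\begin{proof}
Let $g=e^{iy\dx^2}U(y,-\infty)1$, which takes values in $1+\W$. By \eqref{Ut} it solves \eqref{lax}. It is continuous in $t$ in the supremum norm. The derivatives $g_j=\dx^jg$, $j\geq1$, are bounded in $\W$ and tend to zero as $y\to-\infty$. All bounds below are locally uniform in $t$.

\emph{Step 1: the initial time.} The function $w_0=v_0-u_0^2$ has $\|w_0\|_*<\infty$, since $H^1(\R)\subset\W$. Let $\phi_0=\int_{-\infty}^yw_0\,dy'$, so that $\dx\phi_0=u_0$. Then $e^{i\phi_0}$ solves the first equation in \eqref{lax} and tends to $1$ in $\C\oplus\W$ as $y\to-\infty$. Hence $g(0)=e^{i\phi_0}$. In particular, $g_x(0)\to0$ in $L^2(\R)$ as $y\to+\infty$.

\emph{Step 2: decay of $g_x$.} We have
\[
(i\dy+\dx^2+V)g_j=-G_j,\qquad G_j=\sum_{m<j}\binom jm(\dx^{j-m}V)\,g_m ,
\]
where $g_0=g$. Since $V\in\cP$,
\[
\|\dx^mV(y)\|_{L^2}\lesssim\jb y^{-m-1/2},\qquad\|\dx^mV(y)\|_{L^\infty}\lesssim\jb y^{-m-1}.
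\]
Thus $G_j\in L^1_yL^2_x$. So $e^{-iy\dx^2}g_j$ converges in $L^2$ as $y\to\pm\infty$. The limit at $-\infty$ is zero, and the limit at $+\infty$ is $\dx^{j-1}f_+(t)$ for some function $f_+$.

Differentiate $g_t=Bg$ in $x$ and let $y\to+\infty$. We get $\partial_tf_+=B_0f_+$. By Step 1, $f_+(0)=0$, and so $f_+\equiv0$. We may therefore integrate from either end:
\[
\|g_j(y)\|_{L^2}\lesssim\int_{|y'|\ge|y|}\|G_j(y')\|_{L^2}\,dy' .
\]
By induction on $j$, $\|G_j(y)\|_{L^2}\lesssim\jb y^{-j-1/2}$ and $\|g_j(y)\|_{L^2}\lesssim\jb y^{1/2-j}$. Using $g_y=i(g_{xx}+Vg)$, an induction on the number of $y$-derivatives gives $g_x,g_y\in\cP$ and $g\in\cA$.

\emph{Step 3: $|g|=1$.} Let $I'\subset I$ be the largest interval containing $0$ on which $\inf|g(t)|>1/2$. On $I'$, the function $V'=V+2(g_x/g)_x$ is locally bounded in $Y$ by Lemma \ref{lem-classes}. By (D1) it is a KP solution. Its initial value is $V_0+2i\dx u_0=\overline{V_0}$.

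Since $\overline V$ is also a KP solution, Theorem \ref{thm-kp} gives $V'=\overline V$. Hence $(g_x/g)_x$ is purely imaginary, and so is $g_x/g\in L^2_x$. Thus $|g|$ does not depend on $x$. Since $g-1\in\W$, we have $|g|=1$ on $I'$. By continuity, $I'=I$.

By Lemma \ref{lem-unimod}, the function $u=-ig_x/g\in\cP$ satisfies \eqref{miura} and \eqref{uform}. The right side of \eqref{uform} is locally bounded in $X$, because $u_x,v\in Y$ and $uu_y\in\cP\cdot\cP\subset X$. Hence $u\in C(I;X)$, and then $u\in C^1(I;X)$. Finally, with $v=\re V$ and $p=\re q$ we have $u\in C(I;Z)$. The relation $q_x=V_y$ gives $\im q=-u_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Existence follows from Theorem \ref{thm-kp} and Proposition \ref{prop-recon}.

For uniqueness, let $u$ be any solution. Substituting \eqref{uform} into $v_{xt}=u_{yt}+2(uu_t)_x$ gives
\[
(v_t+v_{xxx}+6vv_x-6u_xu_{xx})_x=3v_{yy}.
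\]
Together with the $x$-derivative of \eqref{uform}, this shows that $v-iu_x$ is a KP solution. So $u_x$, and hence $u$, is determined by $u_0$.

By Theorem \ref{thm-kp} and \eqref{qdef}, the functions $V$ and $q$ depend continuously on $u_0$. So does $u$, since \eqref{uform} implies
\[
u(t)=e^{tL}u_0+6\int_0^te^{(t-s)L}(\re V\,\im V)\,ds .\qedhere
\]
\end{proof}

\section{Formation of Singularities}\label{sec-sing}

\subsection{The binary Darboux transformation}

Given $(u,f,c)\in Z\times\cS\times(\R\setminus\{0\})$, let $V=v-iu_x$ and define
\begin{equation}\label{tau}
\psi=\psi[V,f],\qquad\psi^\sharp=\psi_x-iu\psi,\qquad\tau=ic+\int_{-\infty}^x\psi\,\overline{\psi^\sharp}\,dx' .
\end{equation}
Both $\psi$ and $\psi^\sharp$ lie in $\cH$. Since $\re\tau_x=\re\psi\overline{\psi_x}$, we have
\begin{equation}\label{retau}
\tau=\tfrac12|\psi|^2+iH,\qquad H=\im\tau .
\end{equation}
Where $\tau\ne0$, put $u^\circ=u-2\im(\tau_x/\tau)$.

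\begin{proposition}\label{prop-darboux}
\begin{enumerate}
\item[(i)] The set of $(u,f,c)$ with $\inf|\tau|>0$ is open. On this set $u^\circ\in Z$, and $\psi/\tau=\psi[V^\circ,f^\circ]$ for some $f^\circ\in\cS$, where $V^\circ$ is the Miura transform of $u^\circ$. The map
\[
\cB(u,f,c)=(u^\circ,f^\circ,-1/c)
\]
is a continuous involution of this set.
\item[(ii)] Let $u(t)$ solve \eqref{mkp}, and form $\tau(t)$ from $(u(t),e^{tB_0}f,c)$. Then $d\tau=\omega(\psi,\overline{\psi^\sharp})$, and $u^\circ$ is a classical solution of \eqref{mkp} where $\tau\neq0$. It is a solution in $Z$ on any time interval on which $\inf|\tau(t)|>0$ for each $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every $u\in Z$ is the initial value of a solution, so we work in the setting of (ii). Take $g$ from Proposition \ref{prop-recon}. By (D1), $\psi^\sharp$ solves the Lax pair of $(\overline V,\overline q)$. So (D2) applies with $\chi=\overline{\psi^\sharp}$.

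We have $\tau_x=\psi\chi$ and $(g\overline\psi)_x=g\chi$. The closed forms $d\tau-\omega(\psi,\chi)$ and $d(g\overline\psi)-\omega(g,\chi)$ thus have no $dx$ component. Their coefficients are therefore independent of $x$, and they vanish as $x\to-\infty$. So both forms are zero.

By (D2) and \eqref{retau}, the function
\[
g^\circ=g\vartheta,\qquad\vartheta=1-|\psi|^2/\tau=-\overline\tau/\tau,
\]
solves the Lax pair of
\[
V^\circ=V+2\dx(\tau_x/\tau),\qquad q^\circ=q+2\dx(\tau_y/\tau).
\]
Since $|g^\circ|=1$ and $-ig^\circ_x/g^\circ=u^\circ$, Lemma \ref{lem-unimod} shows that $u^\circ$ solves \eqref{mkp} and has Miura transform $V^\circ$.

By Lemma \ref{lem-classes}, $\tau_x,\tau_y\in\cP$. Since $\tau$ is bounded, $\tau\in\cA$, and it depends continuously on $(u,f,c)$. If $\inf|\tau|>0$, the same lemma gives
\[
V^\circ-V,\ q^\circ-q\in\dx\cP\subset Y,\qquad u^\circ-u=i\overline\vartheta\,\dx(|\psi|^2/\tau)\in X,\qquad\psi/\tau\in\cH,
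\]
all with continuous dependence. Thus $u^\circ\in Z$, Lemma \ref{lem-psi}(ii) supplies $f^\circ$, and $\cB$ is continuous. This also completes the proof of (ii).

Finally, let $\psi^\circ=\psi/\tau$. Using $|\psi|^2=\tau+\overline\tau$, we find
\[
\psi^\circ_x-iu^\circ\psi^\circ=\frac{\psi^\sharp}\tau-\frac\psi\tau\,\frac{\overline{\tau_x}}{\overline\tau}=-\frac{\psi^\sharp}{\overline\tau}.
\]
So the function \eqref{tau} built from $(u^\circ,f^\circ,-1/c)$ has $x$-derivative $-\tau_x/\tau^2$ and tends to $1/(ic)$ as $x\to-\infty$. It equals $1/\tau$, and therefore $\cB^2$ is the identity.
\end{proof}

\subsection{A nondegenerate zero}

In the setting of Proposition \ref{prop-darboux}(ii), the zeros of $\tau$ are those of the $C^1$ map
\[
F=(\psi,H):\ (x,y,t)\longmapsto\C\times\R .
\]
Call a zero \emph{nondegenerate} if $dF$ is invertible there. At any zero, the formula for $\omega$ gives
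\begin{equation}\label{Hder}
H_x=0,\qquad H_y=|\psi_x|^2 .
\end{equation}
In particular, $\psi_x\ne0$ at a nondegenerate zero.

\begin{lemma}\label{lem-zero}
For $u=0$ there are $f\in\cS$ and $c>0$ such that $F$ has exactly one zero at time $t=0$, this zero is nondegenerate, and $\liminf_{|(x,y)|\to\infty}H(x,y,0)>0$.
\end{lemma}

\begin{proof}
Here $\psi=e^{iy\dx^2+tB_0}f$ and $H=c+\int_{-\infty}^x\im(\psi\overline{\psi_x})\,dx'$.

\emph{Step 1: existence of a zero.} Let $\mathcal E$ be the space of $f$ with $\hat f\in C_c^\infty(-\infty,0)$. Its restrictions are dense in $H^4(-\infty,1)$. Indeed, an annihilating functional is an element of $H^{-4}(\R)$ supported in a half-line, whose Fourier transform vanishes on a half-line. It is zero by the Paley--Wiener theorem and boundary uniqueness for Hardy functions.

Choose $f_0\in C_c^\infty(\R)$ equal to $x+ix^3$ near $0$, with $\int_{-\infty}^0\im(f_0\overline{f_0'})\,dx<0$. The inequality can be achieved by adding $\beta(x)e^{ix}$, with $\beta$ real, large, and supported far to the left. Take $f\in\mathcal E$ with $f(0)=0$ and close to $f_0$ in $H^4(-\infty,1)$. Put
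\[
c=-\int_{-\infty}^0\im(f\overline{f'})\,dx>0 .
\]
Then $F$ vanishes at the origin. There we have \eqref{Hder} and
\[
\psi_x=f',\qquad\psi_y=if'',\qquad\psi_t=-4f''',\qquad H_t=-8\im(f''\overline{f'}).
\]
For $f_0$ these values are $1$, $0$, $-24i$ and $0$, and $dF$ is invertible. So the zero is nondegenerate for $f$ as well.

At $t=0$, the standard asymptotics of free waves give
\[
\im(\psi\overline{\psi_x})+\frac{k|\hat f(k)|^2}{4\pi|y|}\bigg|_{k=x/2y}\longrightarrow0\quad\text{in }L^1_x,\text{ as }|y|\to\infty .
\]
Since $\hat f$ is supported in $k<0$, we get $H\ge c-o(1)$ uniformly in $x$. For bounded $y$, the limits of $H$ as $x\to\pm\infty$ are also at least $c$.

Now $H$ depends continuously on $(f,c,t)$ in the supremum norm. So there are a closed disc $D$ and $\delta>0$ such that $H$ is bounded below by a positive constant outside $D$, for $|t|\le\delta$ and all parameters near $(f,c)$.

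\emph{Step 2: making all zeros nondegenerate.} The free wave with initial value $e^{-x^2}$ has no zeros at $t=0$. After decreasing $\delta$, it has none in $D\times[-\delta,\delta]$. So for the family $(f+ae^{-x^2},c')$, the derivative of $F$ with respect to $(a,c')\in\C\times\R$ is onto there.

By Sard's theorem, there are parameters arbitrarily close to $(0,c)$ for which all zeros with $|t|<\delta$ are nondegenerate. The zero from Step 1 persists. After translating $t$, the zeros at time $0$ form a finite nonempty set of nondegenerate zeros $p_j=(x_j,y_j,0)$, $1\le j\le m$.

\emph{Step 3: separating the zeros.} Replace $f$ by $f+s\rho$, with $\rho\in\cS$, and let $\psi_\rho$ be the free wave with initial value $\rho$. For small $s$, the zeros near time $0$ are smooth curves $p_j(s)$. Their velocities at $s=0$ satisfy
\[
dF(p_j)\,\dot p_j=-\big(\psi_\rho(p_j),\,h_j\big),\qquad h_j=2\im\int_{-\infty}^{x_j}\psi_\rho\overline{\psi_x}\,dx .
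\]
In particular $|h_j|\le2\|\rho\|_{L^2}\|f'\|_{L^2}$.

Since $H_y(p_1)\ne0$, the form $dH(p_1)$ is not a multiple of $dt$. So there is $\zeta\in\C$ for which $dF(p_1)^{-1}(\zeta,0)$ has a nonzero $t$-component. Choose $\rho$ so that
\[
\psi_\rho(x,y_1,0)=\zeta e^{-(x-x_1)^2/\kappa^2}.
\]
As $\kappa\to0$, we have $\|\rho\|_{L^2}\to0$ and $\psi_\rho(p_j)\to0$ for $j\ne1$, while $\psi_\rho(p_1)=\zeta$. For small $\kappa$, the $t$-component of $\dot p_1$ therefore differs from that of every other $\dot p_j$. For small $s\ne0$, the point $p_1(s)$ is the only zero at its time. Translate $t$ once more.
\end{proof}

\subsection{Proof of Theorem \ref{thm-blowup}}

\emph{Step 1: the open set.} Take $(f,c)$ from Lemma \ref{lem-zero} and translate time. We obtain $T_0>0$ and a closed disc $D$ such that, for the background $0$:
\begin{enumerate}
\item[(a)] $H$ is bounded below by a positive constant on $(\R^2\setminus D)\times[0,2T_0]$;
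\item[(b)] $F$ has exactly one zero in $\R^2\times[0,2T_0]$; it is nondegenerate and occurs at a time in $(0,2T_0)$.
\end{enumerate}

By Theorem \ref{thm-local}, for $b_0$ near $0$ in $Z$, the solution $b(t)$ of \eqref{mkp} with $b(0)=b_0$ exists on $[0,2T_0]$. Form $F$ from $(b(t),e^{tB_0}f_1,c)$. By Lemma \ref{lem-psi}, \eqref{lax} and the formula for $\omega$, the map $F$ and its first derivatives depend continuously on $(b_0,f_1)$, uniformly on $\R^2\times[0,2T_0]$. Hence (a) and (b) hold for all $(b_0,f_1)$ in an open neighborhood $\mathcal W$ of $(0,f)$.

Write $\cB(0,f,c)=(u_*,f^\circ,-1/c)$, and define
\[
\mathcal O=\big\{u_0\in Z:\ \cB(u_0,f^\circ,-1/c)\text{ is defined and lies in }\mathcal W\times\{c\}\big\}.
\]
By Proposition \ref{prop-darboux}(i), $\mathcal O$ is open and contains $u_*$. Moreover, each $u_0\in\mathcal O$ is the first component of $\cB(b_0,f_1,c)$ for some $(b_0,f_1)\in\mathcal W$.

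Let $p_*=(x_*,y_*,T)$ be the corresponding zero. By Proposition \ref{prop-darboux}(ii),
\begin{equation}\label{urep}
u=b-2\im(\tau_x/\tau)
\end{equation}
is a classical solution away from $p_*$, and a solution in $Z$ on $[0,T)$ and on $(T,2T_0]$. By uniqueness, on $[0,T)$ it is the solution with initial value $u_0$.

\emph{Step 2: the profile.} Multiplying $\psi$ by a nonzero constant, and $\tau$ by its squared modulus, does not change \eqref{urep}. So we may assume $\psi_x(p_*)=1$.

By \eqref{Hder} and the implicit function theorem, the equations $\re\psi=H=0$ define a $C^1$ curve $(x(t),y(t),t)$ through $p_*$. On this curve $\psi=i\lambda(t)$, with $\lambda$ real and $\lambda(T)=0$. Nondegeneracy gives $\lambda'(T)\ne0$. Hence $\psi_x$ and $\psi^\sharp$ both equal $1+O(|\lambda|)$ on the curve. By \eqref{retau} and the formula for $\omega$, on the curve we have
\[
\tau=\tfrac12\lambda^2,\qquad\tau_x=i\lambda+O(\lambda^2),\qquad\tau_{xx}=1+O(|\lambda|),\qquad\tau_y=i+O(|\lambda|).
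\]

Put $x'=x-x(t)$, $y'=y-y(t)$ and $r=|\lambda|+|x'|+|y'|^{1/2}$. Taylor's formula gives, for small $r$,
\[
\tau=\tau_0+O(r^3),\qquad\tau_x=\dx\tau_0+O(r^2),\qquad\tau_0=\tfrac12(\lambda^2+x'^2)+i(y'+\lambda x').
\]
For all $r$ we have $|\tau_0|\gtrsim r^2$ and $|\dx\tau_0|\le r$. So there is $r_0>0$ such that
\[
\tau_x/\tau=\dx\tau_0/\tau_0+O(1)\qquad\text{for }0<r\le r_0 .
\]
For $r\ge r_0$ and $t$ near $T$, both quotients are bounded, by (a) and (b). The background $b$ is bounded too. Finally, a direct computation gives
\[
-2\im\frac{\dx\tau_0}{\tau_0}=\frac1\lambda Q\Big(\frac{x'}\lambda,\frac{y'}{\lambda^2}\Big).
\]
This proves the estimate in (ii).

Taking $\lambda=1$ in the last formula gives $|Q|\le4(1+x^2)^{-1/2}$, and $Q(0,0)=-4$. Therefore $\|u(t)\|_{L^\infty}=4/|\lambda(t)|+O(1)$. In particular $T=\sup I(u_0)$, and the theorem is proved. \qed

\appendix
\section{Function Spaces}\label{app}

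\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item[(i)] We have $\|f\|_*\lesssim\|f\|_2$ and $\|f\|_N^2\lesssim\|f\|_{N-1}\|f\|_{N+1}$. The space $Y_c$ is dense in each $Y_N$. The group $e^{tL}$ is strongly continuous on $X$ and on each $Y_N$.
\item[(ii)] We have $\|\jb{D_x}^{-1}\dx(VW)\|_0\lesssim\|V\|_4\|W\|_0$. For $N\ge10$,
\[
\|\jb{D_x}^{-1}\dx(VW)\|_N\lesssim\|V\|_{N-1}\|W\|_N+\|V\|_N\|W\|_{N-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Cauchy--Schwarz inequality in $\xi$ gives
\[
\|f(y)\|_\W\lesssim\jb y^{-1}\big\|(1+\jb y^2D_x^2)|D_x|^{-1/2}f(y)\big\|_{L^2}.
\]
Apply it again in $y$ to obtain the first bound. The second holds because the three vector fields are skew-symmetric on $Y_0$. Density follows by cutting off and mollifying in Fourier space. The group $e^{tL}$ is unitary on $L^2$ and on $Y_0$, it commutes with $\dx$ and $\dy$, and $y\dx e^{tL}=e^{tL}(y\dx-6t\dy)$.

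(ii) The left side of the first estimate is at most $\|VW\|_{L^2_yH^{-1/2}_x}$. Functions in $W^{1,\infty}(\R)$ are multipliers on $H^{-1/2}$, and $\|V\|_{L^\infty_yW^{1,\infty}_x}\lesssim\|V\|_4$. The second estimate follows from the first and the Leibniz rule, since $N/2+4\le N-1$.
\end{proof}

With $J=x+2iy\dx$, define Fr\'echet spaces of smooth functions on $\R^2$ by
\begin{align*}
\cA&=\{a:\ \Gamma^\alpha a\in L^\infty\text{ for all }\alpha\},\\
\cP&=\{f:\ \textstyle\sup_y\jb y^{1/2}\|\Gamma^\alpha f(\cdot,y)\|_{L^2}<\infty\text{ for all }\alpha\},\\
\cH&=\{\psi:\ \textstyle\sup_y\|J^j\dx^k\dy^l\psi(\cdot,y)\|_{L^2}<\infty\text{ for all }j,k,l\}.
\end{align*}

\begin{lemma}\label{lem-classes}
The following inclusions and operations are continuous.
\begin{enumerate}
\item[(i)] $\cA$ is an algebra, and $1/a\in\cA$ if $\inf|a|>0$. The spaces $X$, $\cP$, $\cH$ are $\cA$-modules.
\item[(ii)] $Y\subset X\cap\cP$, $X\subset\cA$, and $\dx X+\dx\cP\subset Y$.
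\item[(iii)] If $f\in\cP$, then $\jb y\Gamma^\alpha f$ is bounded for all $\alpha$. Hence $\cP+y\cP\subset\cA$ and $\cP\cdot\cP\subset X$.
\item[(iv)] If $\psi_1,\psi_2\in\cH$, then $\psi_1\overline{\psi_2}\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Leibniz rule and $J(a\psi)=aJ\psi+2i(y\dx a)\psi$.

For (ii), the inequality $\jb y^{1/2}\le|\xi|^{-1/2}(1+\jb y|\xi|)$ shows that $\jb y^{1/2}\Gamma^\alpha f\in L^2$ if $f\in Y$. Sobolev embedding then gives the first two inclusions. For the last, use $\||D_x|^{1/2}f\|_{L^2_x}^2\le\|f\|_{L^2_x}\|f_x\|_{L^2_x}$. If $f\in\cP$, the right side is $O(\jb y^{-2})$.

The same product bounds $\|f\|_{L^\infty_x}^2$, which gives (iii).

For (iv), use the identity
\[
2iy\,\dx(\psi_1\overline{\psi_2})=J\psi_1\,\overline{\psi_2}-\psi_1\overline{J\psi_2}.
\]
It implies that $\|\psi(y)\|_{L^\infty}\lesssim\jb y^{-1/2}$ for $\psi\in\cH$. It also shows that $\Gamma^\alpha(\psi_1\overline{\psi_2})$ is a sum of products of the same kind.
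\end{proof}

\begin{remark}\label{rich}
Every real smooth function agrees, on any given bounded set, with an element of $Z$. Write the function there as $\dx\phi_1$, with $\phi_1\in C_c^\infty(\R^2)$ real. Fix a real $\beta\in C_c^\infty(1,2)$ with $\int\beta=1$. For large $M$, put
\[
\phi=\phi_1+\frac{\theta(y)}{M\jb y}\,\beta\Big(\frac x{M\jb y}\Big).
\]
The function $v=\phi_y+\phi_x^2$ has mean zero in $x$ exactly when
\[
\theta'=-\int\big(\dy\phi_1+(\dx\phi_1)^2\big)\,dx-\frac{\|\beta'\|_{L^2}^2}{M^3\jb y^3}\,\theta^2 .
\]
For large $M$ this equation has a bounded solution on $\R$. The primitive $G=\int_{-\infty}^xv\,dx'$ is then supported in $|x|\le2M\jb y$, and its derivatives of order $k$ are $O(\jb y^{-1-k})$. Thus $v=G_x\in Y$, $p=G_y\in X$, and $u=\phi_x\in Z$.
\end{remark}

\end{document}
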